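\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\HH}{\mathscr H}
\newcommand{\ZZ}{\mathscr Z}
\newcommand{\YY}{\mathscr Y}
\newcommand{\XX}{\mathscr X}
\newcommand{\CC}{\mathscr C}
\newcommand{\DD}{\mathscr D}
\newcommand{\EE}{\mathscr E}
\newcommand{\KK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\ba}{\mathbf a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak f}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\what}{\widehat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
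\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Asymptotic Stability for the BO--ZK Equation]{Asymptotic stability of solitary-wave solutions to the BO--ZK equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Benjamin-Ono--Zakharov-Kuznetsov equation
\[
u_t+uu_x-\HH u_{xx}+u_{xyy}=0,\qquad (x,y)\in\rr^2,\ t\in\rr^+ .
\]
Its ground-state solitary waves are shown to be asymptotically stable, as are well-separated sums of such waves ordered by speed. The perturbation has to be small only in $L^2$. The result applies to every weak solution of finite energy, so no well-posedness hypothesis is needed. The main step is to exclude embedded eigenvalues of the linearized equation. This is done without numerical computation, although the solitary wave is not explicit.
\end{abstract}

\maketitle

\section{Introduction}

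Our aim is to determine what becomes of a perturbed solitary wave of the Benjamin-Ono--Zakharov-Kuznetsov (BO--ZK) equation
\begin{equation}\label{bozk}
u_t+uu_x-\HH u_{xx}+u_{xyy}=0,\qquad (x,y)\in\rr^2,\ t\in\rr^+,
\end{equation}
as $t\to\infty$. The operator $\HH$ is the Hilbert transform in $x$, with kernel $\mathrm{p.v.}\,1/(\pi x)$. The model comes from the study of electromigration in thin conductors \cite{jcms,lmsv}.

Esfahani, Pastor and Bona \cite{epb} constructed ground-state solitary waves for \eqref{bozk}, and for its version with nonlinearity $u^pu_x$, $0<p<4$. Presuming a suitable well-posedness theory, they showed that the set of ground states is stable in the energy space when $p<4/3$. Local well-posedness is known for smoother data \cite{cp,rv} (see also \cite{nas}, where $\HH$ has the opposite sign), but these results do not reach the energy space. To our knowledge, nothing has been published on the convergence of a perturbed wave.

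Much more is known for the two equations from which \eqref{bozk} takes its name. The theory goes back to the work of Pego and Weinstein \cite{pw} and of Martel and Merle \cite{mm} on generalized Korteweg-de Vries equations; see also \cite{ma,mmt}. For the Benjamin-Ono equation
\[
u_t+uu_x-\HH u_{xx}=0,
\]
Kenig and Martel \cite{km} proved asymptotic stability in the energy space. Their spectral analysis uses the explicit form of the soliton. Stability under perturbations that are small only in $L^2$ has been obtained from complete integrability, in \cite{mv} for the Korteweg-de Vries equation and in \cite{bkv} for the Benjamin-Ono equation. For the Zakharov-Kuznetsov equation
\[
u_t+uu_x+\Delta u_x=0,
\]
asymptotic stability is due to C\^ote, Mu\~noz, Pilod and Simpson \cite{cmps} in two dimensions and to Farah, Holmer, Roudenko and Yang \cite{fhry} in three. Sums of waves are treated in \cite{pv}. These proofs rest on spectral conditions that are verified numerically; see also \cite{hr}.

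From now on we replace $u$ by $2u$, so that \eqref{bozk} reads
\begin{equation}\label{eq}
u_t=\partial_x(A_0u-u^2),\qquad A_0=\HH\partial_x-\partial_y^2 .
\end{equation}
The solitary waves are $Q_c(x-ct,y)$, $c>0$, where $Q_c(x,y)=cQ(cx,\sqrt c\,y)$ and $Q$ is the ground state of
\begin{equation}\label{gs}
Q+A_0Q=Q^2 .
\end{equation}
The profile $Q$ is neither explicit nor radial, and it decays only like $x^{-2}$.

The main result is Theorem \ref{main}. For a single wave it says the following. \emph{Let $u$ be any finite-energy weak solution of \eqref{eq} with $\|u(0)-Q_c\|_{L^2}\le\delta$, where $\delta$ is small. Then there is a path $z(t)$ in $\rr^2$ and a speed $c^+=c+O(\delta)$ such that $\dot z(t)\to(c^+,0)$ and}
\begin{gather*}
\sup_{t\ge0}\|u(t)-Q_c(\cdot-z(t))\|_{L^2(\rr^2)}\le C\delta,\\
\lim_{t\to\infty}\|u(t)-Q_{c^+}(\cdot-z(t))\|_{L^2(x>C\delta^4t)}=0 .
\end{gather*}
Such solutions exist globally for all data of finite energy. The theorem also gives integrated decay of the local energy and stability in the energy norm, and it covers sums of waves.

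The paper proceeds as follows. Section \ref{s:waves} collects the facts about $Q$ that are needed, among them its nondegeneracy and an explicit bound on one of its moments. In Section \ref{s:spec} the linearized equation is shown to have no embedded eigenvalues. We start from Martel's dual virial identity \cite{ma}. As in \cite{fhry,hr}, it contains a rank-two term with no sign. The new point is that, for an eigenfunction, this term can be absorbed by the energy of the eigenfunction, with constants that can be computed by hand. Section \ref{s:weak} shows that every finite-energy weak solution obeys the local law of mass. Section \ref{s:decay} contains a local decay estimate for the linearized flow at the $L^2$ level, and the stability theorem is deduced from it in Section \ref{s:stab}.

\begin{remark}
Only the power $p=1$ is treated. It is the physical case, and the only integer in the range $0<p<4/3$. Convergence in the whole plane cannot be expected, because radiation and slow solitary waves are left behind. Since $\|Q_c\|_{L^2}=c^{1/4}\|Q\|_{L^2}$, a solitary wave of size $\delta$ travels at a speed of order $\delta^4$. This matches the region $x>C\delta^4t$.
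\end{remark}

\noindent{\bf Notation and Preliminaries.} We write $z=(x,y)$, $\jx=(1+x^2)^{1/2}$, $\ip fg=\int f\bar g$ and $\|f\|=\|f\|_{L^2}$. The Fourier variables are $(\xi,\eta)$. Put
\[
D=-i\partial_x,\quad |D|=\HH\partial_x,\quad A=1+A_0,\quad m=1+|\xi|+\eta^2,\quad\Omega=\xi m .
\]
Thus $A$ and $\partial_xA$ have symbols $m$ and $i\Omega$, and
\begin{equation}\label{comm}
[A,x]=\HH,\qquad[\partial_xA,x]=A+|D| .
\end{equation}
For a real function of one variable with $\jx g\in L^2$,
\begin{equation}\label{hilb}
x\HH g=\HH(xg)+\frac1\pi\int g\,dx,\qquad\int xg\,\HH g\,dx=\frac1{2\pi}\Big(\int g\,dx\Big)^2 .
\end{equation}
The energy space $\ZZ$ has the norm $\|f\|_\ZZ=\|A^{1/2}f\|$, and the energy is
\[
\EE(u)=\tfrac12\|A_0^{1/2}u\|^2-\tfrac13\textstyle\int u^3 .
\]
The space $\ZZ$ is compactly embedded in $L^2_{loc}$, and by \cite{epb},
\begin{equation}\label{gn}
\|f\|_{L^4}^4\le C\|f\|\,\|A_0^{1/2}f\|^3 .
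\end{equation}
Finally, $\DD$ is the class of smooth functions all of whose derivatives, including the function itself, are $O(\jx^{-2}e^{-|y|/4})$.

\section{Solitary waves}\label{s:waves}

Let $C_*$ be the best constant in the inequality
\begin{equation}\label{sob}
\|f\|_{L^3}\le C_*\|f\|_\ZZ
\end{equation}
for real $f$. It is attained \cite[Sections 2 and 4]{epb}. A \emph{ground state} is a positive extremal, normalized so that it solves \eqref{gs}. Given a ground state $Q$, set
\[
L=A-2Q,\qquad\Lambda Q=Q+xQ_x+\tfrac12yQ_y,\qquad M=\tfrac12C_*^{-6}.
\]
Much of the first lemma is in \cite{epb}. We include a short proof of the form used here.

\begin{lemma}\label{basic}
Extremals of \eqref{sob} do not change sign. After a translation, any ground state $Q$ is even in $x$ and in $y$, and non-increasing in $|x|$ and in $|y|$. Moreover $Q,xQ_x,yQ_y\in\DD$, $L\nabla Q=0$, and
\begin{gather}
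LQ=-Q^2,\quad L(xQ_x)=|D|Q,\quad L(yQ_y)=-2Q_{yy},\quad L\Lambda Q=-Q,\label{Lid}\\
\textstyle\int Q=\|Q\|^2=M,\quad\||D|^{1/2}Q\|^2=\frac23M,\quad\|Q_y\|^2=\frac13M,\quad\int Q^3=2M,\label{poh}\\
\ip{xQ_x}Q=-\tfrac12M,\qquad\ip{\Lambda Q}Q=\tfrac14M,\qquad\ip{xQ_x}{|D|Q}=0.\label{poh2}
\end{gather}
\end{lemma}

\begin{proof}
The operator $A^{-1}$ is convolution with
\[
K(x,y)=\int_0^\infty e^{-t}\,\frac{t}{\pi(t^2+x^2)}\,\frac{e^{-y^2/4t}}{\sqrt{4\pi t}}\,dt,
\]
which is positive and strictly decreasing in $|x|$ and in $|y|$. If $f$ is extremal, then $g=|f|f$ maximizes $\ip{K*g}g/\|g\|_{L^{3/2}}^2$. Hence $g$ has one sign, say $g\ge0$, and $f$ is a positive multiple of $K*g>0$. Steiner symmetrization in $x$ cannot increase this quotient. By the strict rearrangement inequality \cite[Theorem 3.9]{ll}, applied to each pair of horizontal lines, the functions $g(\cdot,y)$ are symmetric decreasing about a common center. The same argument applies in $y$.

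By \eqref{gn}, $Q^2\in L^2$. Since $1/m\in L^2$, we get $\what Q\in L^1$. So $Q$ is bounded and tends to zero at infinity, and \eqref{gs} gives $Q\in H^\infty$. Let $\varpi=\jx^{-2}e^{-|y|/2}$. Then $K*\varpi\le C_0\varpi$ with $C_0=\int_0^\infty(1+t)e^{-3t/4}dt$. Iterating the inequality $Q\le K*(C\varpi+Q/(2C_0))$ gives $Q\lesssim\varpi$. The derivatives obey the same bound, by induction from $\partial^\gamma Q=K*\partial^\gamma(Q^2)$. The identities \eqref{Lid} follow from \eqref{gs} and \eqref{comm}. As $|D|Q=Q^2-Q+Q_{yy}$, we also find $xQ_x=K*(2xQQ_x+|D|Q)\in\DD$.

Extremality gives $\|Q\|_\ZZ^2=\int Q^3=2M$. Pairing the second and third identities in \eqref{Lid} with $Q$ gives $\||D|^{1/2}Q\|^2=2\|Q_y\|^2=\frac13\int Q^3$, and integrating \eqref{gs} gives $\int Q=\|Q\|^2$. Integration by parts and \eqref{hilb} yield \eqref{poh2}.
\end{proof}

The kernel of $L$ has to be identified. Equation \eqref{gs} also governs standing waves of the half-wave-Schr\"odinger equation, where this question was raised in \cite{bik} and studied in \cite{ghs}. Our argument borrows Ginibre's duplication of variables \cite{gin} and Lieb's device of replacing a matrix by its absolute value \cite{lieb}.

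Let $\mathbb H$ consist of the real functions $F(z,z')$ in $L^2(\rr^2\times\rr^2)$ that are even in $z$ and even in $z'$. Let $F^\sharp$ be the operator on $L^2(\rr^2)$ with kernel $F(a+b,a-b)$. Up to a constant factor, $F\mapsto F^\sharp$ is an isometry of $\mathbb H$ onto the real symmetric Hilbert--Schmidt operators that commute with the reflection $Jf(a)=f(-a)$. Exchanging $z$ and $z'$ turns $F^\sharp$ into $F^\sharp J$. Define
\[
\CC=\{F\in\mathbb H:\ F^\sharp\ge0\},\qquad\KK=A^{-1/2}\otimes A^{-1/2}.
\]
By the spectral theorem, each $F\in\mathbb H$ splits as $F=F_+-F_-$ with $F_\pm\in\CC$ orthogonal. We put $\widetilde F=F_++F_-$, so that $\|\widetilde F\|=\|F\|$.

\begin{lemma}\label{cone}
If $F,G\in\CC$, then $\int FG\ge0$, and $FG\in\CC$ provided $FG\in L^2$. A function $F\in\mathbb H$ lies in $\CC$ if and only if $\what F(p-q,p+q)$ is a positive semidefinite kernel in $(p,q)$. Finally, $\KK\CC\subset\CC\cap L^4$.
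\end{lemma}

\begin{proof}
The product of two nonnegative operators has nonnegative trace, and the pointwise product of their kernels is positive semidefinite by Schur's theorem. The second assertion follows by conjugating $F^\sharp$ with the Fourier transform. By \eqref{gn} and Minkowski's inequality, $\KK$ maps $L^2$ into $L^4$.

It remains to see that $(m(p+q)m(p-q))^{-1/2}$ is a positive semidefinite kernel. We have $m(p\pm q)=\mathsf a\pm\mathsf b$, where
\[
\mathsf a=1+\max(|p_1|,|q_1|)+p_2^2+q_2^2,\qquad\mathsf b=\sgn(p_1q_1)\min(|p_1|,|q_1|)+2p_2q_2 .
\]
Since $\min(s,s')$ is positive semidefinite on $[0,\infty)$, so are $\mathsf b$ and $e^{-t\mathsf a}$ for $t>0$. Hence so is $\mathsf a^{-k}$ for $k>0$. Now $(\mathsf a^2-\mathsf b^2)^{-1/2}$ is a series in $\mathsf b^{2k}\mathsf a^{-2k-1}$ with positive coefficients.
\end{proof}

\begin{proposition}\label{nondeg}
There is exactly one even ground state $Q$, and the kernel of $L$ is spanned by $Q_x$ and $Q_y$.
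\end{proposition}

\begin{proof}
For real $Y\in L^2(\rr^4)$ put $G=A_{z'}^{-1/2}Y$. By \eqref{sob} and Minkowski's inequality,
\begin{equation}\label{tens}
\|\KK Y\|_{L^3}\le C_*\|G\|_{L^3_{z'}L^2_z}\le C_*\|G\|_{L^2_zL^3_{z'}}\le C_*^2\|Y\| .
\end{equation}
Suppose equality holds throughout and $Y\neq0$. The last equality says that almost every non-zero $G(z,\cdot)$ is extremal, and so has one sign. The middle one says that the functions $G(z,\cdot)^2$ are proportional. Together with the first, this shows that $\KK Y$ is a tensor product of two extremals.

Let $Q,Q'$ be even ground states and $Y=A^{1/2}Q\otimes A^{1/2}Q'$. Expanding the cubes and using Lemma \ref{cone}, we get
\[
\textstyle\int(\KK\widetilde Y)^3\ge\int(\KK Y)^3=C_*^6\|\widetilde Y\|^3 .
\]
So $\widetilde Y$ gives equality in \eqref{tens}, and $\KK\widetilde Y=Q_1\otimes Q_2$ for two even ground states. Moreover $Q_1\otimes Q_2\pm Q\otimes Q'=2\KK Y_\pm\in\CC$. The corresponding kernels on the Fourier side are continuous, and their diagonals are $M(\what Q_2\pm\what{Q'})(2p)$. Thus $\what Q_2\ge|\what{Q'}|$, with equality because the $L^2$-norms agree.

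The function $\what Q_2\ge0$ is positive near the origin, and $m\what Q_2=(2\pi)^{-2}\what Q_2*\what Q_2$. It is therefore positive everywhere. By continuity $\what{Q'}=\what Q_2>0$. The kernel belonging to $\KK Y_-$ then vanishes on the diagonal, so $Y_-=0$ and $Q\otimes Q'\in\CC$. In the same way $Q'\otimes Q\in\CC$. For $X=(Q\otimes Q')^\sharp$ this means $X\ge0$ and $XJ\ge0$. Hence $X$ vanishes on odd functions, $X=XJ$, and $Q=Q'$. We record that
\begin{equation}\label{QQ}
Q\otimes Q\in\CC,\qquad\what Q>0 .
\end{equation}

The second variation of \eqref{sob} shows that $L\ge0$ on $\{Q^2\}^\perp$. So the compact operator $P=A^{-1/2}QA^{-1/2}\ge0$ fixes $h=A^{1/2}Q$ and is at most $\frac12$ on $h^\perp$. Also $\ker L=A^{-1/2}\ker(P-\frac12)$.

Suppose $\ker L$ contains a non-zero function that is even in $z$. Then the largest eigenvalue of $P\otimes P$ on the antisymmetric elements of $\mathbb H$ is $\frac12$. Its eigenfunctions are $F=h\otimes g-g\otimes h$ with $g$ even and $Pg=g/2$. Antisymmetry means that $F^\sharp$ vanishes on even functions, so $\widetilde F$ is antisymmetric too. The operator $P\otimes P=\KK(Q\otimes Q)\KK$ preserves $\CC$. Its quadratic form is therefore at least as large at $\widetilde F$ as at $F$, and $\widetilde F$ is again such an eigenfunction. Applying $\KK$, we obtain an even $f\in\ker L$, $f\ne0$, with $Q\otimes f-f\otimes Q\in\CC$. By \eqref{Lid}, $f$ is orthogonal to $Q$ and $Q^2$.

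For $k\in\rr^2$, the function $(\cos k\cdot z'-\cos k\cdot z)Q(z)Q(z')$ lies in $\CC$, because its first factor equals $2\sin(k\cdot a)\sin(k\cdot b)$. Pairing it with $Q\otimes f-f\otimes Q$ gives $2M\what{Qf}(k)\ge0$. But $\ip{Qf}Q=0$ and $\what Q>0$. Hence $Qf=0$, a contradiction.

It remains to consider elements of $\ker L$ that are odd in $x$ or odd in $y$. On functions odd in $x$, the compact operator $Q^{1/2}A^{-1}Q^{1/2}$ has a positive integral kernel on $\{x>0\}$. It has the eigenfunction $-Q^{1/2}Q_x$, nonnegative there, with eigenvalue $\frac12$. By the Perron--Frobenius theorem this eigenvalue is simple. The variable $y$ is treated in the same way.
\end{proof}

Let $\XX$ be the subspace of $\ZZ$ that is $L^2$-orthogonal to $Q$, $Q_x$ and $Q_y$.

\begin{corollary}\label{coer}
If $f\in\ZZ$ and $f\perp Q$, then $\ip{Lf}f\ge0$, with equality only for $f\in\ker L$. On $\XX$, the form $\ip{Lf}f$ is equivalent to $\|f\|_\ZZ^2$.
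\end{corollary}

\begin{proof}
The form has at most one negative direction, and $\ip{L\Lambda Q}{\Lambda Q}=-M/4$. So it is nonnegative on the $L$-orthogonal complement of $\Lambda Q$, which is $Q^\perp$. A null vector in $Q^\perp$ satisfies $Lf=\lambda Q$, and pairing with $\Lambda Q$ gives $\lambda=0$. The last claim follows because $\int Q|f|^2$ is weakly continuous on $\ZZ$.
\end{proof}

The next lemma is the only estimate on $Q$ in which the size of a constant matters.

\begin{lemma}\label{moment}
$\ip{L(xQ)}{xQ}<\frac34M$.
\end{lemma}

\begin{proof}
Put $q(y)=\int Q\,dx$ and
\[
\Pi=\frac1{2\pi}\int q^2dy,\quad X=\int x^2(Q^2+Q_y^2),\quad Y=\int x^2Q^3,\quad\Sigma=\||D|^{1/2}(xQ)\|^2 .
\]
Pair $A(xQ)=xQ^2+\HH Q$ with $xQ$ and use \eqref{hilb}. This gives
\[
X+\Sigma=Y+\Pi,\qquad\ip{L(xQ)}{xQ}=\Pi-Y .
\]
Next, $x\HH Q_x=\HH(xQ_x)$, so \eqref{hilb} with $g=xQ_x$ shows that $\int x^3Q_x|D|Q=\Pi$. Multiplying \eqref{gs} by the bounded function $x^3Q_x$ therefore gives $\frac32X=Y+\Pi$. Hence $3\Sigma=Y+\Pi$. Also $M/2=-\ip{xQ}{Q_x}\le(\frac23M\Sigma)^{1/2}$, that is, $\Sigma\ge\frac38M$. Consequently
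\begin{equation}\label{m1}
\ip{L(xQ)}{xQ}=2\Pi-3\Sigma\le2\Pi-\tfrac98M .
\end{equation}

Let $\rho(y)=\int Q^2dx$. Then $q-q''=\rho$ and $|\what\rho|\le M$. Apply the sharp one-dimensional inequality $\|g\|_{L^4}^4\le3^{-1/2}\|g\|^3\|g'\|$ of Sz.-Nagy \cite{nagy} to $g=\sqrt\rho$. Since $\|g'\|\le\|Q_y\|$, it gives $\int\rho^2\le M^2/3$. Thus
\begin{equation}\label{m2}
4\pi^2\Pi=\int\frac{|\what\rho|^2d\eta}{(1+\eta^2)^2}\le\frac14\cdot\frac{2\pi M^2}3+M^2\int_{-1}^1\Big(\frac1{(1+\eta^2)^2}-\frac14\Big)d\eta=\frac{5\pi}{12}M^2 .
\end{equation}

To bound $M$, test \eqref{sob} with $f=(1+\frac{16}9x^2)^{-1}\sech^2(ky)$, where $k^2=5/12$. One finds
\[
\|f\|^2=\frac\pi{2k},\quad\||D|^{1/2}f\|^2=\tfrac23\|f\|^2,\quad\|f_y\|^2=\tfrac13\|f\|^2,\quad\textstyle\int f^3=\frac35\|f\|^2 .
\]
So $M\le\frac12\|f\|_\ZZ^6/(\int f^3)^2=50\pi/(9k)$. This is less than $9\pi$, because $50^2\cdot\frac{12}5=6000<81^2$. By \eqref{m2}, $\Pi<\frac{15}{16}M$, and \eqref{m1} finishes the proof.
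\end{proof}

\section{Embedded Eigenvalues}\label{s:spec}

The virial operator of the dual linearized equation $v_t=Lv_x$ is
\[
H=L+|D|+W,\qquad W=-2xQ_x\ge0 .
\]
From \eqref{comm} and Lemma \ref{basic},
\begin{equation}\label{HQ}
HQ=\partial_xL(xQ),\qquad\ip{HQ}Q=0,\qquad\textstyle\int W=2M .
\end{equation}

\begin{lemma}\label{Hpos}
If $g\in\ZZ$ is orthogonal to $(xQ)_x$, then
\[
\ip{Hg}g\ge\min_{\lambda\in\mathbb C}\||D|^{1/2}(g-\lambda Q)\|^2 .
\]
\end{lemma}

\begin{proof}
Write $\ip gQ=Ma$ and $\ip g{|D|Q}=Mb$. By \eqref{poh2}, the function $g+(2a-b)xQ_x-2b\Lambda Q$ is orthogonal to $Q$. So the form of $L$ is nonnegative on it. Expanding with \eqref{Lid} and \eqref{poh2}, we find
\[
\ip{Lg}g\ge M\big(|b|^2-4\re a\bar b\big).
\]
The hypothesis says that $\ip gW=2Ma$, so $\int W|g|^2\ge2M|a|^2$ by the Cauchy--Schwarz inequality. Finally,
\[
\||D|^{1/2}g\|^2=\||D|^{1/2}(g-\tfrac32bQ)\|^2+\tfrac32M|b|^2 .
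\]
The terms in $a$ and $b$ add up to $M(2|a-b|^2+\frac12|b|^2)\ge0$.
\end{proof}

\begin{theorem}\label{noeig}
If $\omega\in\rr\setminus\{0\}$, $f\in H^\infty(\rr^2)$ and $\partial_xLf=i\omega f$, then $f=0$.
\end{theorem}

\begin{proof}
Taking complex conjugates, we may assume $\omega>0$. Put $v=Lf/\omega$, so that $Dv=f$ and $Lv_x=i\omega v$. Since $LQ_x=0$ we have $f\perp Q$, and then $v\perp\Lambda Q$ by \eqref{Lid}. Let $f_e$ and $f_o$ be the parts of $f$ that are even and odd in $x$. Both are orthogonal to $Q$, so
\[
E_e=\ip{Lf_e}{f_e}\ge0,\qquad E_o=\ip{Lf_o}{f_o}\ge0,\qquad E:=\ip{Lf}f=E_e+E_o .
\]
Because $Dv$ and $DQ$ are orthogonal to $Q$, we have for every $\lambda\in\mathbb C$
\begin{equation}\label{krein}
E/\omega=\ip v{Dv}=\ip{v-\lambda Q}{D(v-\lambda Q)}\le\||D|^{1/2}(v-\lambda Q)\|^2 .
\end{equation}

Pair $Lv_x=i\omega v$ with $k^{-1}\sin(kx)v$, take real parts and let $k\to0$. In view of \eqref{comm}, the result is $\ip{Hv}v=0$. Set
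\[
\alpha=\frac2M\ip v{(xQ)_x},\qquad\tau=\ip v{HQ},\qquad g=v-\alpha Q .
\]
Then $g\perp(xQ)_x$, and $0=\ip{Hg}g+2\re\bar\alpha\tau$ by \eqref{HQ}. Lemma \ref{Hpos} and \eqref{krein} give
\begin{equation}\label{key}
E/\omega\le2|\alpha||\tau| .
\end{equation}

Both factors on the right are controlled by the energy. Let
\[
\psi=2\Lambda Q-(xQ)_x=Q+xQ_x+yQ_y .
\]
Then $\psi\perp Q$ and $L\psi=-Q-Q_{yy}$, whence $\ip{L\psi}\psi=\|Q_y\|^2=M/3$. The Cauchy--Schwarz inequality for $L$ on $Q^\perp$ gives
\[
|\alpha|=\frac2{M\omega}|\ip{Lf_e}\psi|\le\frac1\omega\Big(\frac{4E_e}{3M}\Big)^{1/2}.
\]
In the same way, by \eqref{HQ},
\[
|\tau|=|\ip{Lf_o}{xQ}|\le\ip{L(xQ)}{xQ}^{1/2}E_o^{1/2}.
\]
Since $2(E_eE_o)^{1/2}\le E$, inequality \eqref{key} implies
\[
E\le\Big(\frac{4\ip{L(xQ)}{xQ}}{3M}\Big)^{1/2}E .
\]
By Lemma \ref{moment}, $E=0$. Corollary \ref{coer} gives $Lf=0$, and so $f=0$.
\end{proof}

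\section{Weak Solutions}\label{s:weak}

\begin{definition}
A finite-energy solution is a real-valued distributional solution $u$ of \eqref{eq} that is weakly continuous, and hence locally bounded, from $[0,\infty)$ to $\ZZ$.
\end{definition}

We use the weights of Kenig and Martel \cite{km},
\[
\Phi_R(x)=R\Big(\frac\pi2+\arctan\frac xR\Big),\qquad\chi_R=(\Phi_R')^{1/2}=\langle x/R\rangle^{-1}.
\]
For Schwartz functions put $\fl_R(f)=-2\re\ip{\partial_xA_0f}{\Phi_Rf}$. Estimates like the next one appear in \cite{km,kmr}.

\begin{lemma}\label{flux}
There is a Hermitian form $\mathfrak r_R$ on $L^2$, acting in $x$ only and of norm at most $C_1/R$, such that
\[
\fl_R(f)=2\||D|^{1/2}(\chi_Rf)\|^2+\|\chi_Rf_y\|^2+\mathfrak r_R(\chi_Rf).
\]
In particular, $\fl_R$ extends continuously to the space $\YY=\{f:\jx^{-1}f\in\ZZ\}$.
\end{lemma}

\begin{proof}
The term in $f_y$ comes from integration by parts. By scaling, it suffices to study $\ip{[\partial_x|D|,\Phi_1]f}f$ in one variable. Write $\chi=\chi_1$. On the Fourier side the commutator has the kernel
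\[
\frac{e^{-|\xi-\zeta|}}2\,\frac{\xi|\xi|-\zeta|\zeta|}{\xi-\zeta}=\frac{e^{-|\xi-\zeta|}}2(|\xi|+|\zeta|)-\mathbf 1_{\xi\zeta<0}\int_1^\infty|\xi\zeta|e^{-s(|\xi|+|\zeta|)}ds .
\]
The first term contributes
\[
2\re\ip{|D|f}{\chi^2f}=2\||D|^{1/2}(\chi f)\|^2-\frac1\pi\iint\frac{(\chi(x)-\chi(x'))^2}{(x-x')^2}f(x)\overline{f(x')}\,dx\,dx' .
\]
The double integral is $O(\|\chi f\|^2)$, because $|\chi(x)-\chi(x')|\le|x-x'|\chi(x)\chi(x')$. For the second term, note that if $s\ge1$,
\[
\Big|\int_0^\infty\xi e^{-s\xi}\what f(\pm\xi)\,d\xi\Big|=\Big|\int\frac{f\,dx}{(s\pm ix)^2}\Big|\lesssim\int\frac{|\chi f|}{s+|x|}\,dx .
\]
By Hilbert's inequality, the norm of the right side in $L^2(ds)$ is $O(\|\chi f\|)$.
\end{proof}

The energy bound alone does not justify the local law of mass. The missing regularity comes from dispersion on short time intervals, an idea of Koch and Tzvetkov \cite{kt}; compare \cite{rv}. Let $\Delta_hu=u(x+h,y,t)-u(x,y,t)$.

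\begin{lemma}\label{besov}
If $u$ is a finite-energy solution and $I$ is a compact time interval, then
\begin{equation}\label{ons}
\|\Delta_hu\|_{L^3(I\times\rr^2)}=o(|h|^{1/3})\qquad\text{as }h\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $P_N$, $N\ge1$, be a smooth dyadic projection to $|\xi|\sim N$, and let $U(t)=e^{t\partial_xA_0}$. After integration in $\eta$, the kernel of $U(t)P_N$ is $|t|^{-1/2}N^{1/2}$ times a sum of two oscillatory integrals over $\zeta\sim1$. Up to sign and a linear term, their phase is $|t|N^2\zeta^2-\mu/\zeta$, where $\mu=y^2/(4|t|N)$. If $\mu\ll|t|N^2$ the second derivative of the phase is $\gtrsim|t|N^2$, and otherwise the third is. Van der Corput's lemma bounds the kernel by $C|t|^{-5/6}N^{-1/6}$. By interpolation,
\[
\|U(t)P_N\|_{L^{3/2}\to L^3}\lesssim|t|^{-5/18}N^{-1/18}.
\]
On an interval $I'$ of length $\tau$, the $TT^*$ argument and Young's inequality then give
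\[
\|U(t)P_Nf\|_{L^3(I'\times\rr^2)}\lesssim\tau^{7/36}N^{-1/36}\|f\| .
\]

Uniformly on $I$ we have $\|\Delta_hu\|\lesssim|h|^{1/2}$, so $\|\Delta_hu\|_{L^4}\lesssim|h|^{1/8}$ by \eqref{gn}. Hence
\[
\|\Delta_h(u^2)\|_{L^{3/2}}\le2\|\Delta_hu\|_{L^{12/5}}\|u\|_{L^4}\lesssim|h|^{3/8}.
\]
Thus $\|P_Nu\|\lesssim N^{-1/2}$ and $\|P_N\partial_x(u^2)\|_{L^{3/2}}\lesssim N^{5/8}$. Duhamel's formula on $I'\subset I$ yields
\[
\|P_Nu\|_{L^3(I'\times\rr^2)}\lesssim\tau^{1/3}\big(\tau^{-5/36}N^{-19/36}+\tau^{13/18}N^{5/8-1/18}\big).
\]
Take $\tau\sim N^{-4/3}$ and add the cubes over a partition of $I$. The result is $\|P_Nu\|_{L^3(I\times\rr^2)}\lesssim N^{-37/108}$. Since $37/108>1/3$, \eqref{ons} follows.
\end{proof}

\begin{lemma}\label{balance}
Let $\iota\in\{0,1\}$, and let $w:I\to\ZZ$ be a real, weakly continuous solution of
\[
w_t=\partial_x(A_0w-\iota w^2)+F,\qquad(1+|D|)^{-1/2}F\in L^\infty(I;L^2),
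\]
on a compact interval $I$. If $\iota=1$, assume that $w$ satisfies \eqref{ons}. Let $\Psi=\Phi_R(x-X(t))$ with $X\in C^1$. Then $\int\Psi w^2$ and $\|w\|^2$ are Lipschitz in $t$, $\frac d{dt}\|w\|^2=2\ip Fw$, and
\[
\frac d{dt}\int\Psi w^2=-\dot X\int\Psi_xw^2-\fl_R\big(w(\cdot+X,\cdot)\big)+\frac{4\iota}3\int\Psi_xw^3+2\ip F{\Psi w}.
\]
\end{lemma}

\begin{proof}
We follow Constantin, E and Titi \cite{cet}. Let $w^h$ be the mollification of $w$ in $x$ at scale $h$. It is bounded in $H^k_xH^1_y$ for all $k$, and $w^h_t$ is bounded in $H^k_xH^{-1}_y$. So the identities hold for $w^h$, with $F^h$ in place of $F$ and with the extra term
\[
2\iota\int(\Psi w^h)_x\big((w^2)^h-(w^h)^2\big),
\]
where $\Psi=1$ for the unweighted identity. By \eqref{ons}, the two factors are $o(h^{-2/3})$ in $L^3(I\times\rr^2)$ and $o(h^{2/3})$ in $L^{3/2}(I\times\rr^2)$. Integrate in time and let $h\to0$. The remaining terms converge because $w^h(t)\to w(t)$ boundedly in $\ZZ$.
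\end{proof}

\begin{proposition}\label{exist}
Every finite-energy solution conserves $\|u(t)\|$ and is continuous with values in $L^2$. For each real $u_0\in\ZZ$ there is a finite-energy solution with $u(0)=u_0$ and
\begin{equation}\label{enin}
\EE(u(t))\le\EE(u(0))\qquad\text{for all }t\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
The first statement follows from Lemmas \ref{besov} and \ref{balance}. For the second, truncate the datum and the nonlinearity to frequencies $|(\xi,\eta)|\le k$. The resulting ordinary differential equation in $L^2$ conserves mass and energy. By \eqref{gn}, $|\int u^3|\lesssim\|u\|^{3/2}\|A_0^{1/2}u\|^{3/2}$. So the solutions $u_k$ are global and bounded in $\ZZ$, with time derivatives bounded in $H^{-3}$. A subsequence converges for each $t$, weakly in $\ZZ$ and strongly in $L^2_{loc}$, to a finite-energy solution $u$. As $u$ conserves mass, the convergence is strong in $L^2$, hence in $L^3$. This gives \eqref{enin}.
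\end{proof}

In particular, a solution given by the local theory on a compact time interval extends to a finite-energy solution. Uniqueness is not asserted and will not be needed.

\section{Local Decay}\label{s:decay}

Fix $R\ge2C_1$, write $\Phi=\Phi_R$ and $\chi=\chi_R$, and put
\[
\|f\|_\YY=\|\chi f\|_\ZZ,\qquad\|f\|_*=\|\chi f\|_{H^{-3}}.
\]
Modulo translations, the linearized flow is generated by
\[
\cA f=\partial_xLf+\ba(f)\cdot\nabla Q,\qquad\ba(f)=\Big(\frac{\ip f{2Q_x^2}}{\|Q_x\|^2},\frac{\ip f{2Q_xQ_y}}{\|Q_y\|^2}\Big).
\]
Since $L\nabla Q_x=2Q_x\nabla Q$, the function $\cA f$ is orthogonal to $Q$ and $\nabla Q$. By \eqref{comm}, $\|\cA f\|_*\lesssim\|\chi f\|$, so $\cA$ is defined on $\YY$. The form $\fb(f)=-2\re\ip{\cA f}{\Phi f}$ extends to $\YY$ as $\fb=\fb_0+\fb_1$, where
\begin{align*}
\fb_0(f)&=\fl_R(f)+\|\chi f\|^2\ge\tfrac12\|f\|_\YY^2,\\
\fb_1(f)&=2\int(\Phi Q_x-\Phi'Q)|f|^2-2\re\ip{\ba(f)\cdot\nabla Q}{\Phi f}.
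\end{align*}
Because $xQ_x\in\DD$, the form $\fb_1$ is weakly continuous on $\YY$.

For a time-harmonic solution, $\fb$ measures the flux of mass arriving from $x=+\infty$. The next lemma says that this flux must be positive. Its proof adapts Agmon's argument for Schr\"odinger operators \cite{ag}.

\begin{lemma}\label{rellich}
Let $\omega\in\rr$, and let $f\in\YY$ be orthogonal to $Q$ and $\nabla Q$. If $\cA f=i\omega f$ and $\fb(f)\le0$, then $f=0$.
\end{lemma}

\begin{proof}
Write $\ba(f)=\ba=(a_1,a_2)$ and
\[
i\omega f=\partial_xAf+F,\qquad F=-2(Qf)_x+\ba\cdot\nabla Q .
\]
Here $\jx F\in H^{-1/2}_xL^2_y$. Take the Fourier transform in $y$. For almost every $\eta$ we have $\what F\in H^1_{loc}$ and $\what f\in H^{-1}_{loc}$ in the variable $\xi$, and $(\Omega-\omega)\what f=i\what F$. The function $\Omega$ is $C^{1,1}$ in $\xi$ with $\Omega_\xi\ge1$, so $\Omega-\omega$ has a single zero $\xi_0=\xi_0(\eta)$. Therefore $\what f$ differs from $i\,\mathrm{p.v.}\,\what F/(\Omega-\omega)$ by a multiple of $\delta_{\xi_0}$. Define $\alpha_\pm=\alpha_\pm(\eta)$ by
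\begin{equation}\label{pv}
\what f=i\,\mathrm{p.v.}\frac{\what F}{\Omega-\omega}+\pi(\alpha_++\alpha_-)\delta_{\xi_0},\qquad\alpha_--\alpha_+=\frac{\what F(\xi_0)}{\Omega_\xi(\xi_0)} .
\end{equation}
Let $\theta(x)=(1+\tanh x)/2$. By Hardy's inequality, \eqref{pv} implies
\begin{equation}\label{asym}
f(x,\eta)=\big(\alpha_+\theta(x)+\alpha_-\theta(-x)\big)e^{i\xi_0x}+r(x),\qquad r\in H^1(\rr).
\end{equation}

We claim that $\alpha_+=0$. Let $\Phi^s=\Phi(\cdot-s)$. The function $\Phi-\Phi^s$ and its derivatives are $O(\jx^{-2})$, and $\chi f(\cdot,\eta)\in H^1$. So for fixed $\eta$ we may pair the equation with $(\Phi-\Phi^s)f$, and Lemma \ref{flux} applies by density. Taking real parts and integrating in $\eta$, we get
\[
\fb(f)=\fb_0\big(f(\cdot+s,\cdot)\big)+2\int(\Phi^sQ_x-\Phi^s_xQ)|f|^2-2\re\ip{\ba\cdot\nabla Q}{\Phi^sf}.
\]
The last two terms tend to zero as $s\to+\infty$, by dominated convergence. Since $\fb(f)\le0$, it follows that $\|\chi f(\cdot+s,\cdot)\|\to0$. Fatou's lemma and \eqref{asym} give $\alpha_+=0$ for almost every $\eta$.

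Suppose $\omega\ne0$. The function $g=f-(i\omega)^{-1}\ba\cdot\nabla Q$ solves $\partial_xLg=i\omega g$ and has the same coefficients $\alpha_\pm$. Put $h=2Qg$, so that $\jx h\in L^2$. Formula \eqref{pv} for $g$ reads
\[
\what g=\mathrm{p.v.}\frac{\xi\what h}{\Omega-\omega}-i\pi\frac{\xi_0\what h(\xi_0)}{\Omega_\xi(\xi_0)}\delta_{\xi_0}.
\]
As $\ip gh$ is real, $\int\xi_0|\what h(\xi_0,\eta)|^2\,\Omega_\xi(\xi_0,\eta)^{-1}d\eta=0$. But $\xi_0$ has the sign of $\omega$, so $\what h(\xi_0,\eta)=0$ almost everywhere. Now $|\Omega-\omega|\ge\frac12m|\xi-\xi_0|$ and $|\xi_0|\le|\omega|$. Hardy's inequality gives
\[
\|A\partial^\gamma g\|\le C_\omega\|\jx\partial^\gamma h\|
\]
whenever the right side is finite. By induction $g\in H^\infty$, and $g=0$ by Theorem \ref{noeig}. Then $f\in\ker L$, and $f=0$ by orthogonality.

Suppose $\omega=0$. Then $Lf+a_1Q-a_2\int_x^\infty Q_y$ does not depend on $x$. For almost every $\eta$ it is square integrable on $x>0$, by \eqref{asym} with $\xi_0=\alpha_+=0$. So it vanishes. Pairing it with $Q_y$ gives $a_2\int(\int Q_y\,dx)^2dy=0$, whence $a_2=0$. Thus $Af=2Qf-a_1Q\in L^2$, so $f\in\ZZ$ and $f-a_1\Lambda Q\in\ker L$. Proposition \ref{nondeg}, \eqref{poh2} and orthogonality force $f=0$.
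\end{proof}

\begin{lemma}\label{resolv}
There are $\nu,C>0$ such that, for all $\omega\in\rr$ and all $f\in\YY$ orthogonal to $Q$ and $\nabla Q$,
\[
\nu\|f\|_\YY^2\le\fb(f)+\frac C{1+\omega^2}\|(\cA-i\omega)f\|_*^2 .
\]
\end{lemma}

\begin{proof}
If not, there are $\omega_k$ and $f_k$ with $\|f_k\|_\YY=1$, $\fb(f_k)\le1/k$ and
\[
(1+\omega_k^2)^{-1/2}\|(\cA-i\omega_k)f_k\|_*\to0 .
\]
We may assume $f_k\rightharpoonup f$ in $\YY$. Then $\fb_1(f)\le-\frac12$, so $f\ne0$, and $\fb(f)\le0$ by lower semicontinuity of $\fb_0$. If $|\omega_k|\to\infty$ along a subsequence, then $\|f_k\|_*\to0$ along it, which is impossible. So we may assume $\omega_k\to\omega$. Then $\cA f=i\omega f$, contrary to Lemma \ref{rellich}.
\end{proof}

\begin{proposition}\label{linear}
Let $e:[0,T]\to\XX$ be real and weakly continuous, and let $e_t=\cA e+g$. Then, with constants independent of $T$,
\[
\nu\int_0^T\|e\|_\YY^2\,dt\le\int_0^T\fb(e)\,dt+\int\Phi\,e(T)^2+C\|e(0)\|^2+C\int_0^T\|g\|_*^2\,dt .
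\]
\end{proposition}

\begin{proof}
Give $\XX$ the inner product $\ip{L\cdot}\cdot$. Then $\cA$ is skew-symmetric on $H^4\cap\XX$. For real $\lambda$ we have $|\xi|/|\lambda-i\Omega|\le|\lambda|^{-1/2}$. So if $|\lambda|$ is large and $h\in H^4\cap\XX$, the equation
\[
f=(\lambda-\partial_xA)^{-1}\big(h-2(Qf)_x+\ba(f)\cdot\nabla Q\big)
\]
can be solved by contraction in $H^4$. The solution satisfies $\lambda f=h+\cA f$, and hence lies in $\XX$. Thus $\cA$ is essentially skew-adjoint and generates a group of isometries of $\XX$.

Continue $e$ beyond $T$ by this group, with $g=0$ there. For $T'>T$, Lemma \ref{balance} with $\iota=0$ gives
\[
\int_T^{T'}\fb(e)\,dt=\int\Phi\,e(T)^2-\int\Phi\,e(T')^2\le\int\Phi\,e(T)^2 .
\]
The transform $\tilde e(\omega)=\int_0^{T'}\exp(-i\omega t)\,e(t)\,dt$ satisfies
\[
(i\omega-\cA)\tilde e=\tilde g+e(0)-\exp(-i\omega T')\,e(T').
\]
Apply Lemma \ref{resolv}, integrate in $\omega$ and use Plancherel's theorem. If $B$ denotes the right side of the desired inequality, the result is
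\[
\nu\int_0^{T'}\|e\|_\YY^2\,dt\le B+C\|e(T')\|_\YY^2 .
\]
The last term is bounded in $T'$, so the integral converges as $T'\to\infty$. The last term therefore tends to zero along a sequence of times $T'$.
\end{proof}

By scaling, the results of this section hold around $Q_c$ for any fixed $c>0$. One replaces $L$ by $c+A_0-2Q_c$ and $R$ by $R/c$, and $\fb_0(f)$ becomes $\fl_{R/c}(f)+c\|\chi_{R/c}f\|^2$.

\section{Stability}\label{s:stab}

\begin{theorem}\label{main}
Let $n\ge1$ and $0<c_1^0<\dots<c_n^0$. There are $\delta_0,C>0$ with the following property. Let $0<\delta\le\delta_0$, and let $u$ be a finite-energy solution of \eqref{eq} such that
\begin{equation}\label{data}
\Big\|u(0)-\sum_{j=1}^nQ_{c_j^0}(\cdot-z_j^0)\Big\|_{L^2}\le\delta
\end{equation}
for some points $z_j^0=(x_j^0,y_j^0)$ with $x_{j+1}^0-x_j^0\ge1/\delta$. Then there are $C^1$ functions $c_j(t)$ and $z_j(t)=(x_j(t),y_j(t))$ for which
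\[
w(t)=u(t)-\sum_{j=1}^nQ_{c_j(t)}(\cdot-z_j(t))
\]
has the following properties.
\begin{enumerate}[(i)]
\item For all $t\ge0$ and all $j$, \ $\|w(t)\|_{L^2}+|c_j(t)-c_j^0|+|\dot z_j(t)-(c_j^0,0)|\le C\delta$.
\item For all $j$, \ $\displaystyle\int_0^\infty\big\|\langle x-x_j(t)\rangle^{-1}w(t)\big\|_\ZZ^2\,dt\le C\delta^2$.
\item There are speeds $c_j^+$ such that $c_j(t)\to c_j^+$ and $\dot z_j(t)\to(c_j^+,0)$ as $t\to\infty$, and
\[
\lim_{t\to\infty}\Big\|u(t)-\sum_{j=1}^nQ_{c_j^+}(\cdot-z_j(t))\Big\|_{L^2(x>C\delta^4t)}=0 .
\]
\item If \eqref{data} holds in the norm of $\ZZ$ and $u$ satisfies \eqref{enin}, then $\|w(t)\|_\ZZ\le C\delta$ for all $t\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Q^j=Q_{c_j^0}$, and let $L^j,\ba^j,\cA^j,\fb^j$ be the objects of Section \ref{s:decay} for the speed $c_j^0$. Put $d(t)=1/(2\delta)+\sigma t$, where $2\sigma$ is the smallest gap between the speeds ($\sigma=1$ if $n=1$). A small number $\kappa$ will be fixed in Step 2, and until then all constants are independent of it. We take $\delta_0\ll\kappa$.

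\smallskip
\emph{Step 1: modulation.} We choose $c_j$ and $z_j$ so that
\[
e_j(t)=w(t,\cdot+z_j(t))\quad\text{is orthogonal to }Q^j\text{ and }\nabla Q^j,\qquad1\le j\le n .
\]
By \eqref{poh2} and parity, the Jacobian of these conditions is close to a fixed invertible diagonal matrix. As $u$ is continuous in $L^2$, the implicit function theorem provides the parameters as long as
\begin{equation}\label{boot}
\|w\|+\sum_j|c_j-c_j^0|<\kappa,\qquad x_{j+1}-x_j>d(t).
\end{equation}
They are $C^1$ because $u\in C^1([0,\infty);H^{-3})$. At $t=0$, the quantities $\|w\|$, $|c_j-c_j^0|$ and $|z_j-z_j^0|$ are $O(\delta)$. Let $[0,T^*)$ be the maximal interval on which \eqref{boot} holds, and let $T<T^*$.

Write $S_k=Q_{c_k}(\cdot-z_k)$ and $\ba_k=\dot z_k-(c_k,0)$. Then
\begin{equation}\label{weq}
w_t=\partial_x(A_0w-w^2)+\sum_kF_k+G,
\end{equation}
where
\[
F_k=-2(S_kw)_x+\ba_k\cdot\nabla S_k-\dot c_k\partial_cS_k,\qquad G=-\sum_{k\ne l}(S_kS_l)_x .
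\]
In the rest of the proof, $\Phi_j$ and $\chi_j$ stand for $\Phi_{R/c_j^0}(x-x_j)$ and $\chi_{R/c_j^0}(x-x_j)$. Set $\ell_j=\|\chi_jw\|_\ZZ$ and
\[
\ell=\sum_k\ell_k+d^{-2},\qquad\lambda=\sum_k\|\chi_kw\|+d^{-2},\qquad\mu=\sum_k(|\ba_k|+|\dot c_k|).
\]
By Lemma \ref{basic}, the functions $S_k$, $\nabla S_k$ and $\partial_cS_k$ are $O(\chi_k^2)$, and $\partial_xS_k=O(\chi_k^3)$, all with exponential decay in $|y-y_k|$. For $j\ne k$ we have $\min(\chi_j,\chi_k)\lesssim1/d$. In the frame of the $j$-th wave, \eqref{weq} therefore becomes
\[
\partial_te_j=\partial_xL^je_j+\ba_j\cdot\nabla Q^j-\dot c_j\,\partial_cQ_c|_{c=c_j^0}+r_j,\qquad\|r_j\|_*\lesssim\kappa(\lambda+\mu)+d^{-2}.
\]
For the quadratic term we used $L^1\subset H^{-2}$ and $\|\chi_jw^2\|_{L^1}\le\kappa\lambda$. Pairing with $Q^j$ and $\nabla Q^j$ gives $|\ba_j-\ba^j(e_j)|+|\dot c_j|\lesssim\|r_j\|_*$. For small $\kappa$ it follows that
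\begin{equation}\label{mod}
\mu\lesssim\lambda,\qquad|\ba_j-\ba^j(e_j)|+|\dot c_j|+\|\partial_te_j-\cA^je_j\|_*\lesssim\kappa\lambda+d^{-2}.
\end{equation}

\smallskip
\emph{Step 2: local decay.} The function $w$ inherits \eqref{ons} from $u$, so Lemma \ref{balance} applies to \eqref{weq}. For any of its weights $\Psi$, and for $\Psi=1$,
\begin{equation}\label{src}
\ip{F_k}{\Psi w}=\int(\Psi_xS_k-\Psi\partial_xS_k)w^2+\int\Psi\,(\ba_k\cdot\nabla S_k-\dot c_k\partial_cS_k)\,w .
\end{equation}
Hence, with constants depending only on $\|\Psi\|_{W^{1,\infty}}$,
\begin{equation}\label{src2}
|\ip{F_k}{\Psi w}|\lesssim\ell_k\ell,\qquad|\ip G{\Psi w}|\lesssim d^{-2}\ell .
\end{equation}

Take $\Psi=\Phi_j$. For $k>j$ we use \eqref{src2}. For $k<j$, the function $\Phi_j\chi_k$ is $O(d^{-1})$ in $L^\infty$ and $O(d^{-1/2})$ in $L^2(dx)$, so \eqref{src} is $O(d^{-1/2}\ell^2)$. For $k=j$, \eqref{mod} shows that twice \eqref{src} equals $-\fb_1^j(e_j)+O(\kappa\ell^2+d^{-2}\ell)$. Also $\dot x_j=c_j^0+O(\kappa)$, and $\int\chi_j^2|w|^3\le\|w\|\,\|\chi_jw\|_{L^4}^2\lesssim\kappa\ell^2$. Altogether,
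\[
\frac d{dt}\int\Phi_jw^2+\fb^j(e_j)\le C\Big(\kappa^{1/2}\ell^2+d^{-2}\ell+\sum_{k>j}\ell_k\ell\Big).
\]
Integrate over $[0,T]$, and apply Proposition \ref{linear} and \eqref{mod}. Put $I_j=\int_0^T\ell_j^2\,dt$ and $I=\delta^2+\sum_jI_j$, which is finite. Since $\int_0^\infty d^{-4}dt\lesssim\delta^3$, we obtain
\[
I_j\le C\Big(\delta I^{1/2}+\kappa^{1/2}I+\sum_{k>j}(I_kI)^{1/2}\Big).
\]
Suppose $I>\delta^2/\kappa$. Descending from $j=n$ to $j=1$, we get $I_j\le C\kappa^{2^{-n}}I$ for every $j$. Then $I\le(\kappa+nC\kappa^{2^{-n}})I$, which is false for small $\kappa$. Fix such a $\kappa$. Then
\begin{equation}\label{int}
\int_0^T\ell^2\,dt\lesssim\delta^2 .
\end{equation}

\smallskip
\emph{Step 3: proof of (i) and (ii).} By \eqref{src2} with $\Psi=1$, $|\frac d{dt}\|w\|^2|\lesssim\ell^2$. So $\|w\|\lesssim\delta$ on $[0,T]$. To control the speeds, put
\[
m_j=\tfrac12\|S_j\|^2+\ip w{S_j}=\tfrac12Mc_j^{1/2}+\ip w{S_j}.
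\]
Since $(c_j+A_0-2S_j)\partial_xS_j=0$, equation \eqref{weq} gives
\[
\dot m_j=\ip{w^2}{\partial_xS_j}+\ip w{\dot c_j\partial_cS_j-\ba_j\cdot\nabla S_j}+\sum_{k\ne j}\ip{F_k}{S_j}+\ip G{S_j}.
\]
The first three terms are $O(\ell^2)$. The last is $O(d^{-3})$: after integration by parts it consists of terms $\int S_j^2\partial_xS_k$ with $k\ne j$, and of terms involving three distinct waves. Thus
\begin{equation}\label{var}
\int_0^T|\dot m_j|\,dt\lesssim\delta^2 .
\end{equation}
Hence $|c_j-c_j^0|\lesssim\delta$, and $|\dot z_j-(c_j^0,0)|\lesssim\delta$ by \eqref{mod}. If $\delta_0$ is small, these bounds improve both inequalities in \eqref{boot}, uniformly in $T$. So $T^*=\infty$, and (i) and (ii) hold.

\smallskip
\emph{Step 4: proof of (iii).} Let $\beta=C_2\delta^4$ and $R'=4C_1/\beta$. For $s\in\rr$, put $\Psi=\Phi_{R'}(x-s-\beta t/2)$ and $f=\Psi_x^{1/2}w$. Lemmas \ref{flux} and \ref{balance}, together with \eqref{gn} and \eqref{src2}, give
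\[
\frac d{dt}\int\Psi w^2\le-\frac\beta4\|f\|^2-\|A_0^{1/2}f\|^2+C\delta\|f\|^{1/2}\|A_0^{1/2}f\|^{3/2}+C_\beta\ell^2 .
\]
By Young's inequality, the first three terms have a nonpositive sum if $C_2$ is a large constant. The constant $C_\beta$ does not depend on $s$. For large $t$ we have $\Psi\ge R'$ on $\{x>\beta t\}$. So for any $t_1\ge0$,
\[
R'\limsup_{t\to\infty}\int_{x>\beta t}w(t)^2\le\int\Psi(t_1)\,w(t_1)^2+C_\beta\int_{t_1}^\infty\ell^2\,dt .
\]
Let $s\to+\infty$, and then $t_1\to\infty$. By \eqref{int}, $\|w(t)\|_{L^2(x>\beta t)}\to0$.

Since $x_j(t)-\beta t\to\infty$, it follows that $\lambda(t)\to0$. Hence $\ba_j\to0$ and $\ip w{S_j}\to0$. By \eqref{var}, $m_j$ has a limit, and so has $c_j$. This proves (iii).

\smallskip
\emph{Step 5: proof of (iv).} Expand the energy of $u=\sum S_j+w$, using $A_0S_j-S_j^2=-c_jS_j$. The interactions between different waves are $O(d^{-2})$, and $c\mapsto\EE(Q_c)+\frac12c_j^0\|Q_c\|^2$ is stationary at $c_j^0$. So by (i),
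\[
\EE(u)+\sum_jc_j^0m_j=\sum_j\Big(\EE(Q^j)+\frac{c_j^0}2\|Q^j\|^2\Big)+\frac12\|A_0^{1/2}w\|^2-\frac13\int w^3+O(\delta^2).
\]
By \eqref{enin} and \eqref{var}, the left side exceeds its initial value by at most $C\delta^2$. Since $\|w(0)\|_\ZZ\lesssim\delta$ and $|\int w^3|\lesssim\delta\|w\|_\ZZ^2$, we conclude that $\|w(t)\|_\ZZ\lesssim\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.

\bibitem{bkv} R. Badreddine, R. Killip and M. Visan, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\rr)$}, arXiv:2606.12951.

\bibitem{bik} Y. Bahri, S. Ibrahim and H. Kikuchi, \emph{Remarks on solitary waves and Cauchy problem for a half-wave-Schr\"odinger equations}, arXiv:1810.01385.

\bibitem{cet} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

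\bibitem{cmps} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson, \emph{Asymptotic stability of high-dimensional Zakharov-Kuznetsov solitons}, Arch. Ration. Mech. Anal. 220 (2016), 639--710.

\bibitem{cp} A. Cunha and A. Pastor, \emph{The IVP for the Benjamin-Ono-Zakharov-Kuznetsov equation in weighted Sobolev spaces}, J. Math. Anal. Appl. 417 (2014), 660--693.

\bibitem{epb} A. Esfahani, A. Pastor and J. L. Bona, \emph{Stability and decay properties of solitary-wave solutions to the generalized BO--ZK equation}, Adv. Differential Equations 20 (2015), 801--834; arXiv:0909.2020.

\bibitem{fhry} L. G. Farah, J. Holmer, S. Roudenko and K. Yang, \emph{Asymptotic stability of solitary waves of the 3D quadratic Zakharov-Kuznetsov equation}, Amer. J. Math. 145 (2023); arXiv:2006.00193.

\bibitem{gin} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970), 310--328.

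\bibitem{ghs} T. Gou, H. Hajaiej and A. G. Stefanov, \emph{On the solitary waves for anisotropic nonlinear Schr\"odinger models on the plane}, arXiv:2303.03312.

\bibitem{hr} J. Holmer and S. Roudenko, \emph{Spectral property for the 2D Zakharov-Kuznetsov equation}, arXiv:2605.27341.

\bibitem{jcms} M. C. Jorge, G. Cruz-Pacheco, L. Mier-y-Teran-Romero and N. F. Smyth, \emph{Evolution of two-dimensional lump nanosolitons for the Zakharov-Kuznetsov and electromigration equations}, Chaos 15 (2005), 037104.

\bibitem{km} C. E. Kenig and Y. Martel, \emph{Asymptotic stability of solitons for the Benjamin-Ono equation}, Rev. Mat. Iberoam. 25 (2009), 909--970.

\bibitem{kmr} C. E. Kenig, Y. Martel and L. Robbiano, \emph{Local well-posedness and blow up in the energy space for a class of $L^2$ critical dispersion generalized Benjamin-Ono equations}, arXiv:1006.0122.

\bibitem{kt} H. Koch and N. Tzvetkov, \emph{On the local well-posedness of the Benjamin-Ono equation in $H^s(\rr)$}, Int. Math. Res. Not. (2003), 1449--1464.

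\bibitem{lmsv} J. C. Latorre, A. A. Minzoni, N. F. Smyth and C. A. Vargas, \emph{Evolution of Benjamin-Ono solitons in the presence of weak Zakharov-Kuznetsov lateral dispersion}, Chaos 16 (2006), 043103.

\bibitem{lieb} E. H. Lieb, \emph{Two theorems on the Hubbard model}, Phys. Rev. Lett. 62 (1989), 1201--1204.

\bibitem{ll} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., Providence, 2001.

\bibitem{ma} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. 38 (2006), 759--781.

\bibitem{mm} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001), 219--254.

\bibitem{mmt} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. 231 (2002), 347--373.

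\bibitem{mv} F. Merle and L. Vega, \emph{$L^2$ stability of solitons for KdV equation}, Int. Math. Res. Not. (2003), 735--753.

\bibitem{nas} A. C. Nascimento, \emph{On the local well-posedness of the Benjamin-Ono-Zakharov-Kuznetsov equation}, arXiv:2609.02423.

\bibitem{pw} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994), 305--349.

\bibitem{pv} D. Pilod and F. Valet, \emph{Asymptotic stability of a finite sum of solitary waves for the Zakharov-Kuznetsov equation}, arXiv:2312.17721.

\bibitem{rv} F. Ribaud and S. Vento, \emph{Local and global well-posedness results for the Benjamin-Ono-Zakharov-Kuznetsov equation}, Discrete Contin. Dyn. Syst. 37 (2017), 449--483.

\bibitem{nagy} B. Sz.-Nagy, \emph{\"Uber Integralungleichungen zwischen einer Funktion und ihrer Ableitung}, Acta Sci. Math. (Szeged) 10 (1941), 64--74.

\end{thebibliography}

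\end{document}
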